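# The entropy of a smooth surface diffeomorphism is computable, and Hölder continuous where it is positive

Claude

*Autonomous unpublished manuscript*

**Abstract.** Milnor asked whether the entropy of an explicit dynamical system can be computed to within a given ε, and whether this can be done in reasonable time. We prove that one algorithm computes the topological entropy of every $C^\infty$ surface diffeomorphism. The same holds for all real Hénon maps. Near every such map of positive entropy, the entropy can be computed in time polynomial in $1/\varepsilon$ and is Hölder continuous. The proof uses the min–max terms of Gao, Avigad and Clarke as the entries of a transfer matrix, together with a new quantitative form of Katok's horseshoe theorem.

## 1. Introduction

### The problem and previous results

Milnor [Mi] asked:

> Given an explicit dynamical system and given ε > 0, is it possible in principle to compute the associated entropy, either topological or measure-theoretic, with a maximum error of ε? In practice, is there an effective procedure to carry out this computation in a reasonable length of time?

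We consider topological entropy. There is an algorithm for piecewise monotone interval maps [MT]. For smooth maps in dimension at least 2, and diffeomorphisms in dimension at least 3, entropy is discontinuous (Misiurewicz; see [Mi]). It therefore cannot be computed from approximations of the map. This leaves surface diffeomorphisms, with the real Hénon family as the basic example.

To my knowledge, the best previous results in this case are the following.

* **Computation.** The entropy of a computable system is a $\Sigma_2$-computable number, and it is computable from above for expansive systems [GHRS]. Rigorous lower bounds are known for particular Hénon parameters [DFT, Fr].
* **Continuity.** Entropy is continuous on $C^\infty$ surface diffeomorphisms, by Katok [Ka], Yomdin [Yo] and Newhouse [Ne]. Burguet [Bu] extended this to $C^r$ diffeomorphisms of large entropy. A modulus of upper semicontinuity is given in [BLY], in terms of a convergence time for which no general estimate is provided. In dimension one, Hölder continuity is known for the quadratic family [Gu].
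* **Hyperbolicity.** Katok's approximation by horseshoes has no rate. Fayad and Zhang [FZ] give a finite-time criterion for positive entropy in the conservative case. Buzzi, Crovisier and Sarig [BCS2] prove strong positive recurrence and exponential tails for a fixed diffeomorphism; see also [BLuY].

### Setting

Fix a closed smooth surface $M$ in a Euclidean space, with the induced metric, and let $d$ be Euclidean distance. To include Hénon maps, we allow a 1-Lipschitz function $\psi:M\to\mathbb R$ and put
$$K(g)=\{x:\psi(g^jx)\ge0\text{ for all }j\in\mathbb Z\},\qquad h(g)=h_{\rm top}(g|K(g)).$$
The empty set has entropy 0. Call $g$ *isolated* if $\psi>0$ on $K(g)$. When $\psi\equiv1$, every $g$ is isolated and $h(g)=h_{\rm top}(g)$.

For the algorithmic statements we assume that $M$ is effectively given. This means that $\delta$-nets, and $\delta$-approximations to the nearest-point projection onto $M$ and its derivative, can be computed in time $\delta^{-O(1)}$. Bounds on the higher derivatives of the projection must also be computable. These conditions hold for nonsingular algebraic surfaces with algebraic coefficients, and every closed surface has such a model.

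An *input* consists of oracles evaluating $g$ and $\psi$ to any accuracy and, for each $r$, a bound on the $C^r$ norms of $g^{\pm1}$. In time bounds, an oracle call of accuracy $\delta$ may cost $\delta^{-O(1)}$. The same cost then suffices to evaluate $Dg$, by finite differences, and $g^{-1}$, by searching a net.

For $\gamma>0$ and $t\ge1$, let $H_\gamma(g,t)$ be the set of points of $K(g)$ whose orbit has an invariant splitting into lines $E^u\oplus E^s$ such that, at every point of the orbit and for all $k\ge0$,
$$\sin\angle(E^u,E^s)\ge 1/t,\qquad \|Dg^k|E^s\|\le te^{-\gamma k},\qquad \|Dg^{-k}|E^u\|\le te^{-\gamma k}.$$
This is a compact hyperbolic set. Finally, put
$$\lambda_{\max}(f)=\lim_n\tfrac1n\log\max(\|Df^n\|_\infty,\|Df^{-n}\|_\infty).$$

### New results

**Theorem 1.** There is an algorithm which, given an isolated $C^\infty$ diffeomorphism $g$ of $M$ and a rational $\varepsilon>0$, outputs a rational number within $\varepsilon$ of $h(g)$.

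**Theorem 2.** Let $r\ge2$ be an integer, and let $f$ be an isolated $C^r$ diffeomorphism with $h(f)>\lambda_{\max}(f)/r$. (If $f$ is $C^\infty$ and $h(f)>0$, this holds for large $r$.) There are a $C^r$ neighbourhood $\mathcal U$ of $f$ and constants $C,c,\gamma>0$ such that:

**(a)** $h_{\rm top}(g|H_\gamma(g,t))\ge h(g)-t^{-c}$ for all $g\in\mathcal U$ and $t\ge C$.

**(b)** One algorithm, using only the oracles for $g$ and $\psi$, computes $h(g)$ to within $\varepsilon\in(0,1)$ in time $C\varepsilon^{-C}$ for all $g\in\mathcal U$.

**(c)** $|h(g)-h(g')|\le C\,d_{C^0}(g,g')^{c}$ for all $g,g'\in\mathcal U$.

The Hénon family is $(x,y)\mapsto(x^2+a-by,\,x)$ on $\mathbb R^2$, with $b\ne0$. As usual, its entropy is that of the set of bounded orbits. The standard family is $(x,y)\mapsto(2x-y+k\sin2\pi x,\,x)$ on $\mathbb T^2$.

**Corollary 3.** In both families, topological entropy is a computable function of the parameters. On each compact parameter set where it is positive, it is Hölder continuous and computable in time polynomial in $1/\varepsilon$.

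The constants in Theorem 2 come from a compactness argument and are not explicit. No time bound is claimed near maps of zero entropy.

### Method

Gao, Avigad and Clarke [GAC] attach a number $\alpha$ to each bounded sentence built from inequalities $u\ge0$ or $u>0$. They replace each inequality by $u$, replace $\wedge,\forall$ by $\min$, and replace $\vee,\exists$ by $\max$. The number $\alpha$ is computable even when truth is undecidable. If $\alpha>-\delta$, the sentence holds after its inequalities are weakened by $\delta$. A sentence with only strict inequalities is true exactly when $\alpha>0$.

We apply this to the sentence "a hyperbolic orbit segment passes through these three cells", and use the *value* $\alpha$ as a transition weight. The weakened sentence still implies shadowing. One of its atoms comes from a partition of unity, so all the codings of one orbit together have weight close to 1. This removes the need for a Markov partition.

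Theorem 1 follows by making the semicontinuity arguments of Katok and Yomdin effective. Theorem 2 also needs the rate in part (a), which is proved in §5.

## 2. Results used

We use the following standard facts freely [KH]: the variational principle, Ruelle's inequality, and the expansiveness and persistence of hyperbolic sets. For an expansive homeomorphism, the entropy is the growth rate of separated sets at any expansivity constant, and it bounds the growth rate of periodic points. For a horseshoe, the upper growth rate of periodic points equals the entropy.

By Ruelle's inequality, an ergodic measure $\nu$ with entropy $h(\nu)>0$ has exponents $\lambda^+\ge h(\nu)$ and $\lambda^-\le-h(\nu)$. We write $\hat\nu^u,\hat\nu^s$ for its lifts to the Oseledets lines in $\mathbb PTM$.

**Fact A** (Katok [Ka], in the form "Katok's approximation" of [ACW]). Let $\nu$ be an ergodic measure of positive entropy for a $C^2$ surface diffeomorphism. There are horseshoes $X_i$ converging to $\operatorname{supp}\nu$ with $\liminf h_{\rm top}(X_i)\ge h(\nu)$. Moreover, any invariant measures $\nu_i$ on $X_i$ converge to $\nu$, and their exponents converge to those of $\nu$.

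By persistence of horseshoes, $h$ is therefore lower semicontinuous at isolated $C^2$ diffeomorphisms.

**Fact B** (Burguet [Bu, Main Theorem], extending [BCS1]). Let $g_k\to f$ in $C^r$. Let $\nu_k$ be ergodic measures of positive entropy for $g_k$ with $\hat\nu_k^u\to\hat\mu$, and let $\zeta>\lambda_{\max}(f)/r$. Then there is a decomposition into invariant probability measures $\hat\mu=(1-\beta)\hat\mu_0+\beta\hat\mu_1^u$, with $\beta\in[0,1]$, such that
$$\limsup h(\nu_k)\le\beta h(\mu_1)+(1-\beta)\zeta .$$
Here $\hat\mu_1^u$ is the unstable lift of a measure $\mu_1$ with $\lambda^+>0\ge\lambda^-$ almost everywhere.

**Fact C** (tail entropy). Let $h^*(g,\delta)$ be the supremum of the entropies of the infinite forward Bowen balls of Riemannian radius $\delta$. If $K$ is compact and invariant, and $\mathcal V$ is an open cover with Riemannian diameters less than $\delta$, then by [Bo, Theorem 2.4]
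$$h_{\rm top}(g|K)\le h(g|K,\mathcal V)+h^*(g,\delta).\tag{1}$$
Let $r\ge2$. Suppose the derivatives of orders $2,\dots,r$ of all the maps $v\mapsto\delta^{-1}\exp_{Gx}^{-1}G(\exp_x\delta v)$ are bounded by 1. Then
$$h^*(G,\delta)\le\tfrac2r\log^+\|DG\|_\infty+C\log r\tag{2}$$
with an absolute constant $C$.

Inequality (2) is Buzzi's estimate [Bz], as stated in [BLY, §3.1]. The last term there is $\frac4r\log\mathrm{Bell}_r+\log(64C_{r,2,2})$, where $C_{r,2,2}$ is the constant of the Yomdin–Gromov algebraic lemma. We have $\mathrm{Bell}_r\le r^r$, and $C_{r,2,2}\le r^{O(1)}$ by [BN, Theorem 1].

## 3. A transfer matrix of min–max terms

In this section $g$ is any $C^2$ diffeomorphism, and constants $C$ depend only on $M$. Let $B\ge2$ be an integer bounding the $C^2$ norms of $g^{\pm1}$. Fix integers $n\ge1$ and $t\ge C$, and put
$$G=g^n,\qquad Z=tB^n,\qquad \rho=Z^{-C_0}.$$
The integer $C_0$ depends only on $M$ and is chosen in Lemma 5. The first and second derivatives of $g^i$, for $|i|\le n$, are bounded by $Z^C$.

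Choose a $\rho$-dense, $\rho/2$-separated set $\mathcal A\subset M$. For $a\in\mathcal A$ let
$$\varphi_a(x)=\frac{(2-d(x,a)/\rho)^+}{\sum_{a'\in\mathcal A}(2-d(x,a')/\rho)^+}.$$
These functions sum to 1 and are $C/\rho$-Lipschitz. With $A=DG(x)$ and $A_-=DG(G^{-1}x)$, define
$$\operatorname{hyp}(x)=\min\Big\{\frac{\|A\|}{t^3},\ \frac{\|A^{-1}\|}{t^3},\ \frac{8t^2\|AA_-\|}{\|A\|\|A_-\|},\ \min_{0\le i<n}t\,\psi(g^ix)\Big\}-1 .$$
For $a_{-1},a_0,a_1\in\mathcal A$, define the min–max term
$$\alpha(a_{-1},a_0,a_1)=\max_{x\in M}\ \min\Big\{\varphi_{a_0}(x),\ \operatorname{hyp}(x),\ \min_{|i|\le1}\Big(3-\frac{d(G^ix,a_i)}{\rho}\Big)\Big\}.\tag{3}$$

Call a table $\tilde\alpha$ *admissible* for $g$ if $\alpha\le\tilde\alpha\le\alpha+1/t$. It defines a nonnegative matrix $W$ indexed by $\mathcal A^2$. The entry from $(a,a')$ to $(a',a'')$ is $\tilde\alpha(a,a',a'')^+$, and all other entries are zero. Writing $\operatorname{spr}$ for spectral radius, put
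$$\hat h=\tfrac1n\log\max(1,\operatorname{spr}W).$$

**Proposition 4.**

1. Every admissible table satisfies $\hat h\le h(g)+C/t$.
2. If $e^{\gamma n}\ge2t^4$ and $\psi\ge2/t$ on $K(g)$, every admissible table satisfies $\hat h\ge h_{\rm top}(g|H_\gamma(g,t))$.
3. An admissible table, and its $\hat h$ to within $1/t$, can be computed in time $Z^C$.
4. If $g'$ satisfies the same bound $B$, then $|\alpha_g-\alpha_{g'}|\le Z^Cd_{C^1}(g,g')$.

The main point is that a path of positive weights determines an orbit to much finer precision than the size of a cell.

**Lemma 5.** Suppose $\tilde\alpha(a_{j-1},a_j,a_{j+1})>0$ for all $j\in\mathbb Z$. Let $x_j$ attain the corresponding maximum in (3). Exactly one $G$-orbit $(y_j)$ satisfies $d(y_j,a_j)\le10\rho$ for all $j$. This orbit lies in $K(g)$, and
$$d(y_j,x_j)\le C\rho/t,\qquad d(y_j,a_j)\le5\rho.$$

*Proof.* Each term in (3) exceeds $-1/t$ at $x_j$. Hence $\operatorname{hyp}(x_j)\ge-1/2$, and $d(G^ix_j,a_{j+i})\le4\rho$ for $|i|\le1$.

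Let $V_j$ be the closed ball of radius $11\rho$ in $T_{a_j}M$. On $V_j$ write
$$F_j=\exp_{a_{j+1}}^{-1}\circ G\circ\exp_{a_j}=A_j+e_j,\qquad A_j=DF_j(0).$$
We have $\operatorname{Lip}e_j\le Z^C\rho$. In these charts, $DG(x_j)$ and $DG(G^{-1}x_j)$ differ from $A_j$ and $A_{j-1}$ by at most $Z^C\rho$. Their singular values lie in $[Z^{-C},Z^C]$. These constants do not depend on $C_0$. So for large $C_0$, the bound on $\operatorname{hyp}(x_j)$ gives
$$\|A_j^{\pm1}\|\ge\frac{t^3}4,\qquad \|A_jA_{j-1}\|\ge\frac{\|A_j\|\|A_{j-1}\|}{32t^2},\qquad \operatorname{Lip}e_j\le t^{-3}.$$

Take singular value decompositions in orthonormal bases:
$$A_jp_j=s_ju_{j+1},\qquad A_jp_j^\perp=s_j'u_{j+1}^\perp,\qquad s_j\ge t^3/4,\quad s_j'\le4/t^3 .$$
Then $\|A_jA_{j-1}\|\le s_js_{j-1}(|\langle p_j,u_j\rangle|+Ct^{-6})$, so $|\langle p_j,u_j\rangle|\ge1/(64t^2)$. Thus $\langle v,p_j\rangle$ and $\langle v,u_j^\perp\rangle$ are linear coordinates on $T_{a_j}M$, and
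$$|v|\le Ct^2\max(|\langle v,p_j\rangle|,|\langle v,u_j^\perp\rangle|).$$

Define $\Psi_j:V_{j-1}\times V_j\times V_{j+1}\to T_{a_j}M$ by
$$\langle\Psi_j(v^-,v,v^+),p_j\rangle=s_j^{-1}\langle v^+-e_j(v),u_{j+1}\rangle,$$
$$\langle\Psi_j(v^-,v,v^+),u_j^\perp\rangle=\langle F_{j-1}(v^-),u_j^\perp\rangle .$$
Both right-hand sides are $Ct^{-3}$-Lipschitz, so $\Psi_j$ is $C/t$-Lipschitz. Taking components along $u_{j+1}$ and $u_{j+1}^\perp$ shows that the system of equations $v_j=\Psi_j(v_{j-1},v_j,v_{j+1})$ is equivalent to the system $v_{j+1}=F_j(v_j)$.

At the coordinates of the triple $(G^{-1}x_j,x_j,Gx_j)$, the value of $\Psi_j$ is $\exp_{a_j}^{-1}x_j$. So the whole image of $\Psi_j$ lies within $C\rho/t$ of this point, and hence in $V_j$. The contraction principle on $\prod V_j$ gives existence, uniqueness and the distance estimates.

Finally, $\psi(g^iy_j)\ge1/(2t)-Z^C\rho\ge0$ for $0\le i<n$, again for large $C_0$. ∎

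*Proof of Proposition 4.*

(1) By Lemma 5, a closed path of length $k$ and positive weight determines a point $y\in K(g)$ with $G^ky=y$. By uniqueness, distinct points obtained in this way are $(k,\rho)$-separated for $G$.

The $j$-th weight on such a path is at most
$$\varphi_{a_j}(x_j)+1/t\le\varphi_{a_j}(G^jy)+C/t .$$
At most $C$ points of $\mathcal A$ lie within $5\rho$ of $G^jy$, and $\sum_a\varphi_a=1$. Hence all closed paths determining a given $y$ have total weight at most $(1+C/t)^k$. Therefore
$$\operatorname{spr}W=\limsup_k(\operatorname{tr}W^k)^{1/k}\le e^{nh(g)}(1+C/t).$$

(2) Write $H=H_\gamma(g,t)$. At each point of $H$, unit vectors $v^u\in E^u$ and $v^s\in E^s$ satisfy $|DGv^u|\ge2t^3$ and $|DGv^s|\le1/(2t^3)$. The angle bound gives $\|DG\|\le2t|DGv^u|$. Testing $AA_-$ on $E^u$ gives $\|AA_-\|\ge\|A\|\|A_-\|/(4t^2)$. Thus $\operatorname{hyp}\ge1$ on $H$.

Say that a sequence $(a_j)$ *codes* $x\in H$ if $\varphi_{a_j}(G^jx)>0$ for all its indices. Testing (3) at $G^jx$ then gives
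$$\alpha(a_{j-1},a_j,a_{j+1})\ge\varphi_{a_j}(G^jx).$$
So the paths $(a_{-1},\dots,a_k)$ coding $x$ have total weight at least 1. Two $(k,4\rho)$-separated points have no such path in common. Hence the sum of the entries of $W^k$ is at least the size of any $(k,4\rho)$-separated subset of $H$.

Applying Lemma 5 to a bi-infinite coding shows that $4\rho$ is an expansivity constant for $G|H$. This proves (2).

(3) The function maximized in (3) is $Z^C$-Lipschitz and can be evaluated to accuracy $1/(10t)$ in time $Z^C$. Evaluate it on a $Z^{-C}$-net and shift the maximum upward by $1/(2t)$. This gives an admissible rational table with denominators $O(t)$. The matrix $W$ has size at most $Z^C$. Its spectral radius is the largest real root of its characteristic polynomial, which can be approximated in polynomial time.

(4) By the chain rule, the function maximized in (3) changes by at most $Z^Cd_{C^1}(g,g')$, uniformly in $x$. So does its maximum. ∎

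## 4. Proof of Theorem 1

We enumerate lower bounds and upper bounds for $h(g)$, and stop when an upper bound is within $\varepsilon$ of a lower bound.

**Lower bounds.** Apply Proposition 4 with $n=t\to\infty$. Parts (1) and (3) give certified lower bounds. Since $g$ is isolated, Fact A provides horseshoes in $K(g)$ with entropy arbitrarily close to $h(g)$, if $h(g)>0$. Each lies in $H_\gamma(g,t)$ for some $\gamma$ and all large $t$. By part (2), the lower bounds converge to $h(g)$. If $h(g)=0$, they converge because $\hat h\ge0$.

**Upper bounds.** Since $p\,h^*(g,\delta)\le h^*(g^p,\delta)$, applying (2) to $g^p$ gives
$$h^*(g,\delta)\le\frac{2\log B}r+\frac{C\log r}p .$$
Choose $r$, and then $p$, to make the right side less than $\varepsilon/2$. The input bounds and the chain rule let us compute a $\delta$ for which the hypothesis of (2) holds.

Choose a finite cover $\mathcal V$ of $M$ by open $d$-balls of rational radius $\delta'$ and Riemannian diameter less than $\delta$. Let $\mathcal W$ be a nonempty set of words of length $k$ in the centres of these balls. By compactness, the corresponding members of $\bigvee_{i<k}g^{-i}\mathcal V$ cover $K(g)$ if and only if, for some $\ell$,
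$$\forall x\in M:\quad\bigvee_{|i|\le\ell}\big(-\psi(g^ix)>0\big)\ \vee\ \bigvee_{w\in\mathcal W}\ \bigwedge_{0\le i<k}\big(\delta'-d(g^ix,w_i)>0\big).$$
This sentence is true exactly when its min–max term is positive. That term is computable, so we can enumerate all such sets $\mathcal W$.

By subadditivity, the infimum of the numbers $\frac1k\log|\mathcal W|$ is $h(g|K(g),\mathcal V)\le h(g)$. By (1), the numbers $\frac1k\log|\mathcal W|+\varepsilon/2$ are upper bounds for $h(g)$. Their infimum is at most $h(g)+\varepsilon/2$, so the algorithm stops. ∎

## 5. Proof of Theorem 2(a)

We cut each periodic orbit into pieces and reassemble the pieces into a bounded number of new periodic orbits. All but one of these have controlled hyperbolicity. The remaining one lies in a set of strictly smaller entropy. The new orbits and the cutting pattern determine the original orbit, and counting gives the rate.

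Fix a neighbourhood $\mathcal U$ of $f$ on which the $C^2$ norms of $g^{\pm1}$ are bounded and $\|Dg^{\pm1}\|\le e^\Lambda$. Put
$$\chi=\frac{h(f)}2,\qquad \omega=1+\frac{2\Lambda}{\chi},\qquad \eta=\frac{\chi}{8(\omega+1)},\qquad\gamma=\frac\chi4 .$$
If $g_k\to f$, every limit of points of $K(g_k)$ lies in $K(f)$. After shrinking $\mathcal U$, we may therefore assume that $\psi$ has a uniform positive lower bound on the sets $K(g)$. By lower semicontinuity, we may also assume $h(g)>\chi$.

### 5.1. An entropy gap

For a tangent line $E=\mathbb Rv$, let $\tau_{g,m}(E)=\frac1m\log(|Dg^mv|/|v|)$. At a point with a hyperbolic or Oseledets splitting, define the *defect*
$$\Delta_{g,m}(x)=(\chi-\tau_{g,m}(E^u_x))^++(\chi+\tau_{g,m}(E^s_x))^+ .$$

The next lemma adapts the way [BCS2] derives recurrence from continuity of exponents.

**Lemma 6.** After shrinking $\mathcal U$, there are $m\ge1$ and $\kappa\in(0,\chi)$ with the following property. If $g\in\mathcal U$ and $\nu$ is an ergodic measure on $K(g)$ with $h(\nu)>h(g)-\kappa$, then $\int\Delta_{g,m}\,d\nu<\eta/8$.

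*Proof.* Otherwise there are $g_k\to f$ and ergodic measures $\nu_k$ on $K(g_k)$ with $h(\nu_k)>h(g_k)-1/k$ and $\int\Delta_{g_k,k!}\,d\nu_k\ge\eta/8$. The sequence $m\mapsto m\int\Delta_{g_k,m}\,d\nu_k$ is subadditive, so
$$\int\Delta_{g_k,m}\,d\nu_k\ge\eta/8\qquad(m\le k).\tag{4}$$

Pass to a subsequence along which $\nu_k$ and both of its lifts converge. The limit $\mu$ of $\nu_k$ is carried by $K(f)$, and $\liminf h(\nu_k)\ge h(f)$ by lower semicontinuity.

Apply Fact B with $\zeta<h(f)$. Necessarily $\beta>0$, so $\mu_1$ is carried by $K(f)$ and $h(\mu_1)\le h(f)$. This forces $\beta=1$. Hence $h(\mu)=h(f)$ and $\hat\nu_k^u\to\hat\mu^u$. The same argument for the inverse maps gives $\hat\nu_k^s\to\hat\mu^s$. By (4), $\int\Delta_{f,m}\,d\mu\ge\eta/8$ for every $m$.

Almost every ergodic component of $\mu$ has entropy $h(f)=2\chi$, and therefore has exponents $\lambda^+\ge2\chi$ and $\lambda^-\le-2\chi$. Dominated convergence gives $\int\Delta_{f,m}\,d\mu\to0$, a contradiction. ∎

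Fix these $m$ and $\kappa$, take $g\in\mathcal U$, and write $\tau=\tau_{g,m}$ and $\Delta=\Delta_{g,m}$. **For the rest of §5, constants $C$ depend only on $M,\psi,f,\mathcal U,m$.** In particular, $\tau$ is $C$-Lipschitz on $\mathbb PTM$.

### 5.2. Regular times

Define
$$S(x)=\sup_{k\ge0}\sum_{i=0}^{k-1}(\Delta(g^ix)-\eta),\qquad U(x)=\sup_{k\ge0}\sum_{i=1}^{k}(\Delta(g^{-i}x)-\eta),\qquad R=S+U.$$
Call $x$ *regular* if $R(x)=0$. Where these functions are finite,
$$U(gx)\ge U(x)+\Delta(x)-\eta,\qquad S(x)\ge S(gx)+\Delta(x)-\eta,\qquad|R(gx)-R(x)|\le\eta.\tag{5}$$
For the last inequality, note that $R(x)$ is the supremum of $\sum_{p\le i<q}(\Delta(g^ix)-\eta)$ over $p\le0\le q$. Extending an interval by one term lowers this sum by at most $\eta$.

A *step* is an orbit segment from one regular time to the next.

**Lemma 7.**

1. The sum of $\Delta$ over a step of length $\ell$ is at least $\eta(\ell-1)/2$.
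2. There are horseshoes $X\subset K(g)$, with entropy arbitrarily close to $h(g)$, in which every orbit is a concatenation of steps of length at most some $T_X<\infty$.

*Proof.* If $S(g^jx)>0$, there is a *witness* interval $[j,j')$ on which the mean of $\Delta$ exceeds $\eta$. In a finite window, choose a witness for the first such $j$, then for the first such time at or after $j'$, and so on. These witnesses are disjoint and cover all times in the window with $S>0$. So the number of those times is at most $\eta^{-1}$ times the sum of $\Delta$ over the witnesses. The same argument, run backwards, applies to $U$.

(1) Let $p<q$ be consecutive regular times. Since $S(g^qx)=U(g^px)=0$, witnesses for the intermediate times can be truncated to $[p,q)$. Hence $q-p-1\le\frac2\eta\sum_{p\le i<q}\Delta(g^ix)$.

(2) Take an ergodic $\nu$ on $K(g)$ with entropy close to $h(g)$. By Lemma 6, $\int\Delta\,d\nu<\eta/8$. Let $X_i$ be given by Fact A. Then $X_i\subset K(g)$ for large $i$.

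Let $\nu_i$ be any invariant measures on $X_i$. Every limit of $\hat\nu_i^u$ is an invariant lift of $\nu$, hence a convex combination of $\hat\nu^u$ and $\hat\nu^s$. Convergence of exponents forces it to be $\hat\nu^u$. Similarly $\hat\nu_i^s\to\hat\nu^s$. Thus, for large $i$, all invariant measures on $X=X_i$ satisfy $\int\Delta<\eta/4$.

It follows that, for some $T$, every orbit segment in $X$ of length at least $T$ has mean defect less than $\eta/4$. All witnesses then have length less than $T$. A window of $\ell$ times therefore contains at most $2(\ell+T)/4$ nonregular times. This is less than $\ell$ when $\ell>T$. ∎

Fix such an $X$. The constants $C$ below do not depend on $X$ or $T_X$.

### 5.3. Gluing steps

We need a version of Katok's shadowing lemma with uniform constants, together with a uniqueness statement. Give $\mathbb R^2$ the maximum norm. Put $\lambda=e^{-\gamma}$ and $Q=1/(\lambda-\lambda^2)$.

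**Lemma 8.** Let $F_j$, $j\in\mathbb Z$, be $C^1$ embeddings of the closed ball of radius $\sigma$ into $\mathbb R^2$. Let $L_j=\operatorname{diag}(c_j,c_j')$, where $|c_j|\ge\lambda^{-2}$ and $|c_j'|\le\lambda^2$. Suppose
$$\|F_j(0)\|\le\frac{\sigma}{2Q},\qquad\|DF_j-L_j\|\le\delta_j\le\frac1{2Q},\qquad\lambda\le\frac{\delta_{j+1}}{\delta_j}\le\lambda^{-1}.$$
Then exactly one sequence in the ball satisfies $v_{j+1}=F_j(v_j)$ for all $j$. Along it there are invariant lines spanned by vectors $(1,s)$ and $(s',1)$ with $|s|,|s'|\le Q\delta_j$. At each iterate the first is expanded by a factor at least $\lambda^{-1}$, and the second is contracted by a factor at most $\lambda$.

*Proof.* Write $F_j=L_j+e_j$, and denote coordinates by superscripts. The orbit equations are
$$v_j^1=c_j^{-1}(v_{j+1}^1-e_j^1(v_j)),\qquad v_j^2=c_{j-1}'v_{j-1}^2+e_{j-1}^2(v_{j-1}).$$
The right-hand sides define a map on sequences with Lipschitz constant at most $\lambda^2+1/(2Q)$. Its value at zero has norm at most $\sigma/(2Q)$. Since $\lambda^2+1/Q=\lambda$, it is a contraction of the ball into itself.

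If $|s|\le Q\delta_j$, the image $w$ of $(1,s)$ under $DF_j$ satisfies
$$|w^1|\ge\lambda^{-1},\qquad|w^2|\le(\lambda^2Q+1)\delta_j=\lambda Q\delta_j\le Q\delta_{j+1}.$$
If a vector $z$ has $|z^1|>Q\delta_j|z^2|$, then $\|z\|\le|z^1|/(Q\delta_j)$. Its image $w$ therefore satisfies
$$|w^1|\ge(\lambda^{-2}-1/Q)|z^1|\ge\lambda^{-1}|z^1|,\qquad|w^2|\le\lambda|z^1|/(Q\delta_j),$$
so $|w^1|>Q\delta_{j+1}|w^2|$.

Thus the horizontal cones of slope $Q\delta_j$ are forward invariant, and the vertical ones are backward invariant. Compactness gives invariant lines inside them. The expansion was shown above, and the contraction factor is at most $\lambda^2+\delta_j\le\lambda$. ∎

**Charts.** Put $|v|_*=\big(\prod_{i=0}^{m-1}|Dg^iv|\big)^{1/m}$. This is homogeneous and comparable to $|v|$, and
$$|Dg\,v|_*=e^{\tau(\mathbb Rv)}|v|_* .$$
For $x\in X$, choose $e^u_x\in E^u_x$ and $e^s_x\in E^s_x$ with $|e^u_x|_*=|e^s_x|_*=1$. With $N=2\omega+1$, define
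$$J_x(v)=e^{-NR(x)}\big(v^1e^{-U(x)}e^u_x+v^2e^{-S(x)}e^s_x\big),\qquad\Phi_x=\exp_x\circ J_x .$$

For unit vectors $v^u\in E_x^u$ and $v^s\in E_x^s$, the definitions give
$$|Dg^kv^u|\ge C^{-1}e^{\chi k/2-R(x)},\qquad|Dg^kv^s|\le Ce^{-\chi k/2+R(x)}.$$
So for some $k\le2R(x)/\chi+C$ we have $1\le|Dg^k(v^u\pm v^s)|\le e^{\Lambda k}|v^u\pm v^s|$. The angle between the two lines is therefore at least $C^{-1}e^{-(\omega-1)R(x)}$. Hence
$$\|J_x\|\le Ce^{-NR(x)},\qquad\|J_x^{-1}\|\le Ce^{(N+\omega)R(x)}.\tag{6}$$

The map $\Phi_{gx}^{-1}g\Phi_x$ is defined on a ball of uniform radius and fixes 0. Its derivative at 0 is a diagonal matrix $\operatorname{diag}(c,c')$. By (5) and the inequality $(N+1)\eta\le\chi/2$,
$$|c|\ge e^{\chi-(N+1)\eta}\ge\lambda^{-2},\qquad|c'|\le e^{-\chi+(N+1)\eta}\le\lambda^2.\tag{7}$$
By (5) and (6),
$$\|D^2(\Phi_{gx}^{-1}g\Phi_x)\|\le Ce^{(\omega-N)R(x)}\le Ce^{-R(x)}.\tag{8}$$

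We also use a second system of charts $\Phi'_x$. It is obtained by replacing $\eta$ with $2\eta$, which gives functions $U',S',R'$, and replacing $N$ with $N'=\omega+1$. Since $2\eta(N'+1)\le\chi/2$ and $2\eta\le\gamma$, the same proofs give (6)–(8) for this system. Both $e^{-R}$ and $e^{-R'}$ change by a factor in $[\lambda,\lambda^{-1}]$ at each iterate.

**Chains.** Let $\sigma>0$ be small. Partition the compact space of triples $(x,E,E')$, where $E,E'$ are lines in $T_xM$, into $P$ *cells* of diameter at most $\sigma^2$. The cell of $x\in X$ is the one containing $(x,E^u_x,E^s_x)$.

A *chain* is a periodic sequence $(x_j)$ in $X$ such that, for each $j$, either $x_{j+1}=gx_j$, or $gx_j$ and $x_{j+1}$ are regular points in the same cell.

A periodic saddle point $y$ *tracks* $x\in X$ if $y=\Phi_x(v)$ for some $\|v\|\le\sigma$, and $|\Delta(y)-\Delta(x)|\le\eta/8$.

**Lemma 9.** There are $\sigma$, $P$ and $C_1$, independent of $g$ and $X$, such that:

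1. Every chain $(x_j)$ of period $n$ has a *shadow*: a saddle point $y\in K(g)$ with $g^ny=y$ such that $g^jy$ tracks $x_j$ for all $j$. If $R(x_j)\le\eta L$ for all $j$, then $y\in H_\gamma(g,C_1e^{\chi L})$. A true periodic orbit is its own shadow.
2. Let $x,x'\in X$. If for each $j\in\mathbb Z$ some point tracks both $g^jx$ and $g^jx'$, then $x=x'$.

*Proof.* (1) Put $F_j=\Phi_{x_{j+1}}^{-1}g\Phi_{x_j}$. If $gx_j\ne x_{j+1}$, then $R=0$ at both points, and their frames $(e^u,e^s)$ agree up to signs within $C\sigma^2$. The transition $\Phi_{x_{j+1}}^{-1}\Phi_{gx_j}$ then has value $O(\sigma^2)$ and derivative $\operatorname{diag}(\pm1,\pm1)+O(\sigma^2)$ at 0. Its second derivative is at most $C$.

Together with (7) and (8), this gives $\|F_j(0)\|\le C\sigma^2$ and shows that, for small $\sigma$, Lemma 8 applies with $\delta_j=C\sigma e^{-R(x_j)}$. We obtain an orbit $y_j=\Phi_{x_j}(v_j)$. It has period $n$ by uniqueness. For small $\sigma$ it lies in $K(g)$, by the uniform lower bound on $\psi$. For a true orbit, $v_j=0$.

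The unstable line at $y_j$ is the image under $D\exp_{x_j}$ of the line spanned by
$$e^u_{x_j}+s\,e^{U(x_j)-S(x_j)}e^s_{x_j},\qquad|s|\le C\sigma e^{-R(x_j)}.$$
It is therefore within $C\sigma$ of $E^u_{x_j}$ in $\mathbb PTM$. The stable line is treated in the same way. Hence $|\Delta(y_j)-\Delta(x_j)|\le C\sigma\le\eta/8$.

Suppose $R(x_j)\le\eta L$ for all $j$. By (6), the derivatives of the charts have norm at most $C$, and their inverses have norm at most $Ce^{(3\omega+1)\eta L}\le Ce^{\chi L}$. The rates and slopes in Lemma 8 then give $y_0\in H_\gamma(g,C_1e^{\chi L})$.

(2) We have $|\Delta(g^jx)-\Delta(g^jx')|\le\eta/4$ for all $j$. Since $R'$ is defined using $2\eta$, this implies
$$R'(g^jx)\le\min\{R(g^jx),R(g^jx')\}.$$
By (6) and the tracking hypothesis,
$$d(g^jx,g^jx')\le C\sigma e^{-(2\omega+1)R'(g^jx)}.$$
Since $N'+\omega=2\omega+1$, the coordinates of $g^jx'$ in the chart $\Phi'_{g^jx}$ have norm at most $C\sigma$. For small $\sigma$, Lemma 8 applies to the second system of charts along the orbit of $x$, on the ball of radius $C\sigma$. The zero sequence is also an orbit in these charts. Uniqueness gives $x'=x$. ∎

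### 5.4. Counting periodic orbits

Let $L\ge2P$ be an integer. Put
$$H=H_\gamma(g,C_1e^{\chi L}),\qquad h_*=\max\{h_{\rm top}(g|H),\ h(g)-\kappa/2\},\qquad z=e^{-\kappa L/(4P)} .$$
We claim that
$$h_{\rm top}(g|X)\le h_*+Pz.\tag{9}$$

Call a step *long* if its length exceeds $L$, and *short* otherwise. By (5), $R\le\eta L$ on short steps.

Let $x\in X$ with $g^nx=x$. If its orbit has no long step, then $x\in H$ by Lemma 9(1). Otherwise, replace $x$ by an iterate so that a long step ends at time 0. This costs a factor of at most $n$ in the count. The time interval $[0,n)$ now splits into $k\ge1$ *groups*. Each group is a possibly empty run of short steps followed by one long step.

**Cutting.** Regard a run of short steps as a walk on the cells, and erase its loops as follows. If the walk starts in cell $v_1$, cut out the segment up to its last visit to $v_1$. Keep the next step, if there is one, and let $v_2$ be the cell it reaches. Cut out the segment up to the last visit to $v_2$, and continue.

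The cells $v_1,v_2,\dots$ are distinct. So the run splits into at most $P$ loops and at most $P-1$ kept steps.

Give each time in a loop the label $v\in\{1,\dots,P\}$ of the cell at which the loop is based. Give the label 0 to all times in kept steps and long steps. This defines a word $w\in\{0,\dots,P\}^n$. Let $n_v$ count the occurrences of $v$, and let $I(w)$ count the maximal constant blocks of $w$. Then $I(w)\le2Pk$ and $n_0\ge kL$, so
$$e^{-\kappa n_0/2}\le z^{I(w)}.\tag{10}$$

**Reassembling.** For each label $v$ that occurs, concatenate in order the orbit segments with that label, and repeat periodically. This is a chain of period $n_v$. For $v\ge1$, this holds because all the segments are loops at cell $v$. For $v=0$, it holds because deleting loops from a closed walk leaves a closed walk.

Let $y^{(v)}$ be the shadow of this chain. Loops contain only short steps, so $y^{(v)}\in H$ for $v\ge1$.

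*The word $w$ and the points $y^{(v)}$ determine $x$.* Indeed, suppose $w_j=v$ and $v$ occurs $i$ times before position $j$. Then $g^iy^{(v)}$ tracks $g^jx$. Two points with the same data therefore coincide, by periodicity and Lemma 9(2).

**The label 0.** Let $Y$ be the closure of the union of the orbits of all points $y^{(0)}$ obtained in this way, for all $n$. It is contained in $H_\gamma(g,C_1e^{\chi T_X})$. So $Y$ is hyperbolic and $\Delta$ is continuous on it.

The label-0 part of a group consists of at most $P$ steps, with total length $\ell\in(L,PT_X]$. By Lemma 7(1), its total defect is at least $\eta(\ell-P)/2\ge\eta\ell/4$. Shadowing changes each defect by at most $\eta/8$. Hence every orbit segment in $Y$ of length $i$ has total defect at least $\eta i/8$, minus a constant independent of $i$.

Thus every invariant measure on $Y$ satisfies $\int\Delta\ge\eta/8$. Lemma 6 and the variational principle give
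$$h_{\rm top}(g|Y)\le h(g)-\kappa\le h_*-\kappa/2 .$$

**The count.** Fix $\xi>0$. Since $g$ is expansive on $H$ and on $Y$, there is $D\ge1$ such that for all $i\ge1$,
$$\#\operatorname{Fix}(g^i|H)\le De^{(h_*+\xi)i},\qquad\#\operatorname{Fix}(g^i|Y)\le De^{(h_*+\xi-\kappa/2)i}.$$
The constant $D$ may depend on $g,X,L,\xi$.

By (10), a given word $w$ arises from at most $D^{P+1}e^{(h_*+\xi)n}z^{I(w)}$ points $x$. Summing over all words,
$$\sum_wz^{I(w)}=(P+1)z(1+Pz)^{n-1}.$$
Consequently
$$\#\operatorname{Fix}(g^n|X)\le e^{(h_*+\xi)n}\Big(D+n(P+1)D^{P+1}(1+Pz)^n\Big).$$
Taking exponential growth rates and letting $\xi\to0$ proves (9).

**Conclusion.** The right side of (9) does not depend on $X$. Lemma 7(2) therefore gives $h(g)\le h_*+Pz$. Once $L$ is so large that $Pz<\kappa/2$, this rules out $h_*=h(g)-\kappa/2$. Hence
$$h(g)\le h_{\rm top}\big(g|H_\gamma(g,C_1e^{\chi L})\big)+Pe^{-\kappa L/(4P)}.$$
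All constants here are uniform on $\mathcal U$. Taking $L=\lfloor\chi^{-1}\log(t/C_1)\rfloor$ proves Theorem 2(a), with any $c<\kappa/(4P\chi)$. ∎

## 6. Polynomial time and Hölder continuity

*Proof of Theorem 2(b).* Use one bound $B$ for all of $\mathcal U$. For a large integer $t$, put $n=\lceil\gamma^{-1}\log(2t^4)\rceil$. Then $Z=tB^n\le t^C$. We may assume $c\le1$. Proposition 4(1),(2) and Theorem 2(a) give
$$|\hat h-h(g)|\le Ct^{-c}\tag{11}$$
for every $g\in\mathcal U$ and every table admissible for $g$. Choose $t$ of order $\varepsilon^{-1/c}$ and apply Proposition 4(3). ∎

*Proof of Theorem 2(c).* By Proposition 4(4), there is $C'$ such that $d_{C^1}(g,g')\le t^{-C'}$ implies $|\alpha_g-\alpha_{g'}|\le1/t$. The table $\max(\alpha_g,\alpha_{g'})$ is then admissible for both maps. By (11),
$$|h(g)-h(g')|\le2Ct^{-c}.$$
This holds for every large $t$, and $h$ is bounded on $\mathcal U$. So $h$ is Hölder continuous for the $C^1$ distance. On the $C^2$-bounded set $\mathcal U$, interpolation gives $d_{C^1}\le C\,d_{C^0}^{1/2}$. This proves (c), after decreasing $c$. ∎

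*Proof of Corollary 3.* The theorems apply directly to the standard family.

For a Hénon map, choose an integer $m\ge2+|a|+|b|$. Along a bounded orbit we have $x_{j+1}+bx_{j-1}=x_j^2+a$. So $s=\sup|x_j|$ satisfies $s^2\le|a|+(1+|b|)s$, which gives $s<m$.

Put $\ell=10m^2$. Take an explicit smooth function $\theta:\mathbb R/\ell\mathbb Z\to[0,1]$ equal to 1 on $[-m,m]$ and supported in $[-2m,2m]$. Define
$$p(x)=\theta(x)(x^2+a)\quad(|x|\le\ell/2),\qquad q(y)=\operatorname{sign}(b)\int_0^y\big(|b|\theta+s_b(1-\theta)\big).$$
Here $s_b>0$ is chosen so that the integral over one period is $\ell$. This is possible because $4m|b|<\ell$.

Then $q$ is a circle diffeomorphism, and $g(x,y)=(p(x)-q(y),x)$ is a diffeomorphism of $(\mathbb R/\ell\mathbb Z)^2$. On the square $[-m,m]^2$ it agrees with the Hénon map, whose coordinates there have absolute value less than $\ell/2$. Thus the maximal invariant set of $g$ in the square is exactly the set of bounded Hénon orbits, and it lies in the interior of the square.

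Rescale to the standard torus, and let $\psi$ be a small positive multiple of $m-\max(|x|,|y|)$. This gives an isolated input computable from $(a,b)$, so Theorem 1 applies. For fixed $m$ and fixed sign of $b$, the map $g$ depends smoothly on $(a,b)$. Theorem 2 therefore applies near each parameter of positive entropy. A finite cover gives the statements for compact parameter sets. ∎
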